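\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Ker}{\operatorname{Ker}}

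\title[The membership problem in Thompson's group $T$]
{Undecidability of the subgroup membership problem\\
in Thompson's group $T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Thompson's group $T$ has a finitely generated subgroup
whose membership problem is undecidable.
More precisely, $T$ contains a free group of rank two whose
intersections with the finitely generated subgroups of $T$ are
exactly its recursively enumerable subgroups.
The finitely generated subgroups can be chosen to act minimally on
the circle.
The proof uses a cocycle from a groupoid of projective germs to an
arbitrary finitely presented group.
A finite graph of types carries each finitely generated group of
piecewise projective maps on which this cocycle is constant into $T$.
We also show that the isomorphism problem for finitely generated
subgroups of $T$ is unsolvable, and that $T$ has finitely generated
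subgroups with unsolvable conjugacy problem and with unsolvable
generation problem.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Thompson's groups $F\subset T\subset V$ are finitely presented groups
of homeomorphisms of the interval, the circle and the Cantor set
\cite{CFP}.
Their word and conjugacy problems are solvable \cite{BM}.
The subgroup membership problem asks for an algorithm which,
given elements $g,h_1,\dots,h_n$, decides whether
$g\in\langle h_1,\dots,h_n\rangle$.
We prove that there is no such algorithm for $T$.
The argument combines graphs of types, the kernel of a groupoid
cocycle and the crossing pattern of closed geodesics on a hyperbolic
surface.

For $V$ the problem is undecidable, because $V$ contains a direct
product of two free groups and Mihailova's theorem applies
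\cite{Mih,Bi}.
For $F$ it is mentioned by Guba and Sapir \cite{GuS} and is recorded
as open by Golan \cite{Go}, who solves the generation problem in $F$
and shows that membership in the closure of a finitely generated
subgroup is decidable.
Membership in finitely generated submonoids of $F$, and hence of $T$,
is undecidable by the theorem of Lohrey, Steinberg and Zetzsche on
$\Z\wr\Z$ \cite{LSZ}.
We know of no earlier answer for subgroups of $T$.
Mihailova's theorem is not available there, since $T$ does not even
contain the product of $\Z$ with a nonabelian free group
(Proposition~\ref{prop:noproduct}).

\begin{maintheorem}\label{intro:membership}
There is a finitely generated subgroup $H\subset T$, acting minimally
on the circle, whose membership problem in $T$ is undecidable.
The halting problem reduces to it, and the distortion of $H$ in $T$
is not bounded by any computable function.
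\end{maintheorem}

The proof is given in Corollary~\ref{cor:membership}.
It rests on the next theorem, which does for $T$ what Mihailova's
fibre product does for a product of free groups.

\begin{maintheorem}\label{intro:intersection}
Let $Q$ be a finitely presented group.
There are a finitely generated free subgroup $\Lambda\subset T$ and
an epimorphism $\pi:\Lambda\to Q$ with the following property.
For every finitely generated subgroup $Q'\subset Q$, there is a
finitely generated subgroup $H\subset T$, acting minimally on the
circle, such that
\[
H\cap\Lambda=\pi^{-1}(Q').
\]
\end{maintheorem}

See Theorem~\ref{thm:intersection}.
Together with Higman's embedding theorem, it shows that finitely
generated subgroups of $T$ are as complicated as the solvability of
the word problem allows.

\begin{maincorollary}\label{intro:higman}
There is a free subgroup $\Phi\subset T$ of rank two such that a
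subgroup $U\subset\Phi$ is recursively enumerable if and only if
$U=H\cap\Phi$ for some finitely generated subgroup $H\subset T$.
\end{maincorollary}

This is proved in Corollary~\ref{cor:higman}.
The starting point is Matui's work \cite{Ma} on wide open subgroupoids
of groupoids of shifts of finite type, which develops the type systems
of Belk, Bleak, Quick and Skipper \cite{BBQS}.
There a subgroupoid is encoded by a graph recording which prefix
replacements it contains.
Overgroups of its commutator subgroup are then controlled by an
equivalence relation which is forced to spread once it is nontrivial.
Kernels of cocycles to finite cyclic groups, and their normalizers,
supply some of the examples.
We apply this scheme on the circle, with a cocycle to an arbitrary
finitely presented group $Q$.

Two things have to be added.
First, a homeomorphism of the circle can change from one projective
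map to another only at a point where the two agree.
We therefore allow breakpoints at the fixed points of the relators of
$Q$, and build a finite graph of types adapted to these points
(Proposition~\ref{prop:embedding}).
Second, the three-cycles used in \cite{Ma} are replaced by the two
halves of a hyperbolic element.
Membership in a subgroup then spreads from one relator to every
relator whose axis crosses it (Proposition~\ref{prop:propagation}).

The same propagation argument encodes the left ideals of the group
ring $\Z Q$ as subgroups of $T$ (Theorem~\ref{thm:ideals}).
This settles three further decision problems.

\begin{maintheorem}\label{intro:further}
\begin{enumerate}
\item Some finitely generated subgroup of $T$ has unsolvable conjugacy
problem.
\item No algorithm decides whether two finite subsets of $T$ generate
isomorphic groups.
\item Some finitely generated subgroup of $T$ has unsolvable
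generation problem.
\end{enumerate}
\end{maintheorem}

See Corollary~\ref{cor:further}.
The corresponding statements for products of free groups are due to
Miller \cite{Mil}.
All our subgroups contain nonabelian free groups, so the results say
nothing about the membership problem in $F$.

Section~\ref{sec:prelim} fixes notation and lists the results that we
quote.
Section~\ref{sec:types} conjugates piecewise projective groups into
$T$.
Section~\ref{sec:cocycle} introduces the cocycle and proves the
propagation statement.
Theorems~\ref{intro:membership} and~\ref{intro:intersection} and
Corollary~\ref{intro:higman} are proved in
Section~\ref{sec:intersection}, and Theorem~\ref{intro:further} in
Section~\ref{sec:ideals}.
Section~\ref{sec:comparison} compares the construction with earlier
ones.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}
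%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Groups act on the left, and $\FF_n$ denotes the free group of rank
$n$.
If $G$ acts on a set $X$, then $\Z[X]$ is the permutation module with
basis $(e_x)_{x\in X}$.
We write $H_1(G)$ for the abelianization of $G$.

\subsection{Thompson's group $T$}

A standard interval is an interval $[m2^{-n},(m+1)2^{-n}]$ contained
in $[0,1]$, where $m,n\geq0$ are integers.
The group $T$ consists of the orientation-preserving homeomorphisms of
$\R/\Z$ which map the members of some finite subdivision into standard
intervals affinely onto standard intervals.
The stabilizer of $0$ is $F$, which is torsion-free.
We refer to \cite{CFP} for these groups.
Put $D:=\Z[1/2]/\Z$.

The following embedding, obtained by blowing up the points of $D$,
is well known.
It is needed only in Section~\ref{sec:ideals}.

\begin{lemma}\label{lem:lamps}
The group $\Z[D]\rtimes T$ embeds in $T$.
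\end{lemma}

\begin{proof}
We attach a standard interval $K(I)$ to each standard interval $I$,
and a standard interval $K(x)$ to each $x\in D$.
Put $K([0,1]):=[0,1/2]$ and $K(0):=[1/2,1]$.
If $I$ has halves $I_0,I_1$ and midpoint $x$, cut $K(I)$ in the ratio
$2:1:1$ and call the parts $K(I_0)$, $K(x)$ and $K(I_1)$.
A subdivision of the circle into standard intervals $I_i$ with
endpoints $x_i$ gives a subdivision into the intervals $K(I_i)$ and
$K(x_i)$, in the same cyclic order.

Given $f\in T$, take such a subdivision as in the definition of $T$.
Let $\hat f\in T$ map $K(I_i)$ affinely onto $K(f(I_i))$ and $K(x_i)$
affinely onto $K(f(x_i))$.
Then $\hat f$ maps $K(x)$ affinely onto $K(f(x))$ for every $x\in D$.
The union of the $K(x)$ is dense, so this property determines
$\hat f$, and $f\mapsto\hat f$ is a homomorphism.

Fix $1\neq z\in F$, and let $z_x\in T$ be the affine copy of $z$
supported in $K(x)$.
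The $z_x$ freely generate a free abelian group, and
$\hat fz_x\hat f^{-1}=z_{f(x)}$.
Each $z_x$ preserves every $K(y)$, whereas $\hat f$ does so only if
$f=1$.
Hence $e_x\mapsto z_x$ and $f\mapsto\hat f$ define an embedding.
\end{proof}

\subsection{Piecewise projective homeomorphisms}

Let $\PP:=\R\cup\{\infty\}$, with the action of
$\Gamma:=\PSL_2(\Z)$ by M\"obius transformations.
A parabolic element of $\Gamma$ has one fixed point, which lies in
$\Q\cup\{\infty\}$.
A hyperbolic element has an attracting and a repelling fixed point,
both quadratic irrationals.
Every subgroup of finite index in $\Gamma$ acts minimally on $\PP$.

Let $\Lambda\subset\Gamma$ be a subgroup.
An orientation-preserving homeomorphism $f$ of $\PP$ is
piecewise $\Lambda$ if $\PP$ is a finite union of closed arcs with
nonempty interior, on each of which $f$ agrees with an element of
$\Lambda$.
These elements are the pieces of $f$.
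Such groups were studied by Monod \cite{Mo}.
We write $f_x^-$ and $f_x^+$ for the pieces on the two sides of a
point $x$, and call $x$ a breakpoint if they differ.
Since $(f_x^-)^{-1}f_x^+$ fixes $x$, a breakpoint either lies in
$\Q\cup\{\infty\}$ or is a quadratic irrational.

\begin{definition}\label{def:halves}
The fixed points of a hyperbolic element $r$ cut $\PP$ into two open
arcs, called the sides of $r$.
A half of $r$ is a homeomorphism which agrees with $r$ on one side and
is the identity elsewhere.
Two hyperbolic elements cross if each side of one contains a fixed
point of the other.
\end{definition}

Thus $r$ is the product of its two halves.
Crossing is a symmetric relation, and it means that the axes meet
transversally in the hyperbolic plane.

\subsection{Decision problems}

The generation problem for a finitely generated group asks whether a
given finite set of words generates the group.
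A subgroup of a finitely generated free group is recursively
enumerable if the set of words representing its elements is.
We use three classical results.

\begin{theorem}\label{thm:classical}
\begin{enumerate}
\item Every group with countably many generators and a recursively
enumerable set of defining relators embeds in a finitely presented
group \cite{Hi}.
\item There is a torsion-free finitely presented group with unsolvable
word problem \cite{CM}.
\item The generation problem for $\FF_6\times\FF_6$ is unsolvable
\cite{Mil}; see also \cite[Section IV.4]{LS}.
\end{enumerate}
\end{theorem}

If a finitely generated group is embedded in $T$, then words in its
generators can be translated into words in the generators of $T$ by
a fixed substitution.
Hence we never need to know that our embeddings are constructed
effectively.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Type graphs of piecewise projective groups}\label{sec:types}
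%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Thurston observed that the piecewise $\Gamma$ homeomorphisms with
rational breakpoints form a group conjugate to $T$
\cite[Section 7]{CFP}.
In this section we allow quadratic irrational breakpoints.
We cut the Farey subdivision along finitely many further orbits, as
one usually refines a Markov partition, and code the resulting graph
by binary prefixes.
The coding is an order-preserving form of the one in
\cite[Proposition 8.3]{Ma}, which goes back to Nyland and Ortega
\cite{NO}.

Put
\[
\alpha_0(x):=\frac{x}{x+1},\qquad \alpha_1(x):=x+1,\qquad
\sigma(x):=-\frac1x.
\]
The elements $\sigma$ and $\alpha_1$ generate $\Gamma$.
The maps $\alpha_0$ and $\alpha_1$ send $[0,\infty]$ onto $[0,1]$ and
$[1,\infty]$.
Let $\cW_n$ be the set of products
$\sigma^\varepsilon\alpha_{i_1}\cdots\alpha_{i_n}$, where
$\varepsilon,i_1,\dots,i_n\in\{0,1\}$, and put $\cW:=\bigcup_n\cW_n$.
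The arcs $u([0,\infty])$, $u\in\cW_n$, form the $n$th Farey
subdivision of $\PP$.
Every point of $\Q\cup\{\infty\}$ is an endpoint in one of these
subdivisions.

\begin{lemma}\label{lem:farey}
For every $g\in\Gamma$, one has $g\cW_n\subset\cW$ for all sufficiently
large $n$.
\end{lemma}

\begin{proof}
Direct computation gives $\sigma^2=1$, $\alpha_1\sigma\alpha_0=\sigma$
and $\alpha_1\sigma\alpha_1=\alpha_0$.
Hence, for $n\geq1$, left multiplication by each of $\sigma$,
$\alpha_1$ and $\alpha_1^{-1}$ maps $\cW_n$ into
$\cW_{n-1}\cup\cW_n\cup\cW_{n+1}$.
The assertion follows by induction on the word length of $g$.
\end{proof}

\begin{proposition}\label{prop:embedding}
Let $E$ be a finitely generated group of piecewise $\Gamma$
homeomorphisms.
There is a homeomorphism $h:\PP\to\R/\Z$ such that
\[
hEh^{-1}\subset T,\qquad h(\Q\cup\{\infty\})\subset D.
\]
\end{proposition}

\begin{proof}
Define a map $\varphi$ on the positive irrationals by
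$\varphi:=\alpha_0^{-1}$ on $(0,1)$ and $\varphi:=\alpha_1^{-1}$ on
$(1,\infty)$.
By Lagrange's theorem on continued fractions, a positive quadratic
irrational has a finite forward $\varphi$-orbit.
We can therefore choose a finite set $C$ of positive irrationals with
$\varphi(C)\subset C$ such that every irrational breakpoint of a
generator of $E$ lies in $\Gamma C$.

The set $C$ cuts $[0,\infty]$ into closed intervals $I_1,\dots,I_k$.
The $2k$ intervals $\alpha_i(I_l)$ also subdivide $[0,\infty]$.
Their endpoints include $C$, because $\varphi(C)\subset C$.
Thus each $I_j$ is a union of consecutive intervals of the form
$\alpha_i(I_l)$.
Let $d_j\geq1$ be their number.

A tile of level $n$ and type $j$ is a pair $(u,j)$ with $u\in\cW_n$.
We regard it as the arc $u(I_j)$.
Its children are the $d_j$ tiles $(u\alpha_i,l)$ for which
$\alpha_i(I_l)\subset I_j$, in their order along the arc.
The tiles of each level subdivide $\PP$, and the tiles of level $n+1$
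are the children of those of level $n$.
The ordered list of the types of the children of a tile depends only
on its type.

Let $B$ be the set of endpoints of tiles.
It contains $\Q\cup\{\infty\}$, and so it is dense.
It also contains $\Gamma C$.
Indeed, for $c\in C$ and every $n$, we have $c=u(\varphi^n(c))$ for
some $u\in\cW_n$.
If $g\in\Gamma$ and $n$ is large, then $gu\in\cW$ by
Lemma~\ref{lem:farey}, and $g(c)=gu(\varphi^n(c))$ is an endpoint of
a tile.

For each $j$, choose a subdivision of $[0,1]$ into $d_j$ standard
intervals.
Choose also a subdivision of $\R/\Z$ into $2k$ standard intervals,
and assign them to the tiles of level zero in cyclic order.
Suppose that a standard interval $J(\tau)$ has been assigned to a tile
$\tau$ of type $j$.
Transport the $j$th subdivision affinely to $J(\tau)$, and assign its
members to the children of $\tau$ in order.

Since $B$ is dense, no tile remains undivided at all later levels.
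Hence an infinite chain of successive children contains infinitely
many tiles with at least two children, and the lengths of the
intervals $J(\tau)$ along the chain tend to zero.
The endpoints of these intervals are therefore dense in $\R/\Z$.
The correspondence between the two sets of endpoints preserves cyclic
order, so it extends to a homeomorphism $h$ with $h(\tau)=J(\tau)$ for
every tile $\tau$.
In particular, $h(B)\subset D$.

Let $\tau=(u,j)$ and $\tau'=(u',j)$ be tiles of the same type.
The map $u'u^{-1}$ carries the descendants of $\tau$ to the
corresponding descendants of $\tau'$.
The increasing affine map $J(\tau)\to J(\tau')$ does the same for the
assigned intervals.
By density of the endpoints, this affine map is the restriction of
$hu'u^{-1}h^{-1}$ to $J(\tau)$.

Finally, let $f$ be a generator of $E$.
Its breakpoints lie in $B$.
If $n$ is large, then on each tile $(u,j)$ of level $n$ the map $f$
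agrees with a single piece $g$, and $gu\in\cW$.
Hence $hfh^{-1}$ maps $J(u,j)$ affinely onto $J(gu,j)$, which proves
that $hfh^{-1}\in T$.
\end{proof}

The finite graph with vertices $1,\dots,k$, in which the ordered edges
leaving $j$ lead to the types of its children, plays the role of the
subgroupoid graph of \cite[Section 3]{Ma}.

\begin{example}
Let $\theta:=(1+\sqrt5)/2$ and $C:=\{\theta^{-1},\theta\}$.
Then $I_1=[0,\theta^{-1}]$, $I_2=[\theta^{-1},\theta]$ and
$I_3=[\theta,\infty]$, with
\[
I_1=\alpha_0(I_1)\cup\alpha_0(I_2),\quad
I_2=\alpha_0(I_3)\cup\alpha_1(I_1),\quad
I_3=\alpha_1(I_2)\cup\alpha_1(I_3).
\]
The transitions of the graph are $1\to(1,2)$, $2\to(3,1)$ and
$3\to(2,3)$.
The homeomorphism $h$ sends the orbit of $\theta$ into $D$, so both
halves of an element of $\Gamma$ fixing $\theta$ become elements
of $T$.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
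\section{The kernel of a cocycle and its normalizer}\label{sec:cocycle}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now fix a finitely presented group $Q$ with generators
$q_1,\dots,q_m$.
We construct a finitely generated piecewise projective group $G$
mapping onto $Q$, and show that certain subgroups of $G$ must contain
all relators of $Q$.

\subsection{The cocycle}\label{subsec:cocycle}

The principal congruence subgroup of level two in $\Gamma$ is freely
generated by
\[
p(x):=x+2,\qquad p'(x):=\frac{x}{2x+1},
\]
and its stabilizer of $\infty$ is $\langle p\rangle$.
Let $\Lambda$ be the kernel of its homomorphism to $\Z/m$ given by
$p\mapsto0$ and $p'\mapsto1$.
By Schreier's method, $\Lambda$ has a free basis of the form
$p,s_1,\dots,s_m$.
Define
\[
\pi:\Lambda\longrightarrow Q,\qquad \pi(p):=1,\quad\pi(s_i):=q_i,
\qquad N:=\Ker\pi.
\]
As $Q$ is finitely presented, $N$ is the normal closure in $\Lambda$
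of a finite set.

Put $X:=\Lambda\infty$, a dense subset of $\PP$ contained in
$\Q\cup\{\infty\}$.
For $x=\lambda\infty\in X$, put
\[
p_x:=\lambda p\lambda^{-1}\in N,\qquad \omega(x):=\pi(\lambda)\in Q.
\]
Neither depends on the choice of $\lambda$.
The element $p_x$ generates the stabilizer of $x$ in $\Lambda$, and
the fibres of $\omega$ are the $N$-orbits in $X$.

The assignment $(\lambda,x)\mapsto\pi(\lambda)$ is a cocycle on the
transformation groupoid of $\Lambda$ acting on $\PP$.
We consider the homeomorphisms on whose germs this cocycle is constant;
they normalize its kernel.

\begin{definition}
Let $\cN$ be the set of piecewise $\Lambda$ homeomorphisms $f$ all of
whose pieces have the same image in $Q$.
This image is denoted by $\pi(f)$.
\end{definition}

The pieces of a product are products of pieces.
Hence $\cN$ is a group containing $\Lambda$, and $\pi:\cN\to Q$ is a
homomorphism.
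The group $\cN$ preserves $X$, and
\begin{equation}\label{eq:equivariance}
\omega(f(x))=\pi(f)\,\omega(x)\qquad(f\in\cN,\ x\in X).
\end{equation}
Both halves of a hyperbolic element of $N$ belong to $\cN$.

\subsection{Crossing relators}

We choose the relators of $Q$ so that their axes form a connected set.

\begin{lemma}\label{lem:density}
For disjoint closed arcs $U,U'\subset\PP$ with nonempty interiors,
there is a hyperbolic element of $N$ whose attracting point lies in
$U$ and whose repelling point lies in $U'$.
\end{lemma}

\begin{proof}
Choose $x,y\in X$ in the interiors of $U$ and $U'$ respectively, and
let $U''$ be the closure of $\PP\setminus U'$.
For large $n$, the map $p_y^n$ sends $U''$ into $U'$, and $p_x^n$
sends $U'$ into $U$.
Thus $p_x^np_y^n\in N$ sends the closed arc $U''$ into $U$, which lies
in the interior of $U''$.
Such an element is hyperbolic, with fixed points as required.
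\end{proof}

\begin{lemma}\label{lem:connected}
There is a finite set $\cR\subset N$ of hyperbolic elements such that
the set $\cC$ of their $\Lambda$-conjugates generates $N$ and is
connected under the crossing relation.
\end{lemma}

\begin{proof}
Fix a hyperbolic element $r_0\in N$.
For $g\in N$, take lifts to $\operatorname{SL}_2(\R)$ and diagonalize
$r_0$.
The trace of $gr_0^n$ then has the form $c\mu^n+c'\mu^{-n}$ with
$|\mu|>1$.
If $c=c'=0$, then $g$ has trace zero and order two, which is
impossible in the free group $\Lambda$.
Hence $gr_0^n$ is hyperbolic for some $n\in\Z$.
It follows that $N$ is normally generated by a finite set $\cR_0$ of
hyperbolic elements containing $r_0$.

Given two hyperbolic elements, some geodesic meets both of their axes
transversally.
This is an open condition on the endpoints of the geodesic.
By Lemma~\ref{lem:density}, some hyperbolic element of $N$ therefore
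crosses both.
For each
\[
r\in\cR_0\cup\{sr_0s^{-1}\mid s=p,s_1,\dots,s_m\},
\]
adjoin to $\cR_0$ a hyperbolic element of $N$ which crosses $r$ and
$r_0$.
Let $\cR$ be the resulting set.

Conjugation by $\Lambda$ permutes the connected components of $\cC$.
The component of $r_0$ contains $sr_0s^{-1}$ for every basis element
$s$, so it is invariant under $\Lambda$.
It contains $\cR$, and hence it is all of $\cC$.
\end{proof}

We fix $\cR$, $\cC$ and $r_0\in\cR$ as in the lemma and its proof.

\begin{definition}\label{def:G}
Let $G\subset\cN$ be the group generated by $\Lambda$ and the halves
of the elements of $\cR$.
\end{definition}

The group $G$ is finitely generated.
It contains both halves of every element of $\cC$, since these are
$\Lambda$-conjugates of generators.

\subsection{Propagation}

The next proposition is the main step.

\begin{proposition}\label{prop:propagation}
Let $J\subset\PP$ be a point or a closed arc, and let $K\subset G$ be
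a subgroup.
Assume the following.
\begin{enumerate}
\item $K$ contains every element of $G$ which fixes $J$ pointwise.
\item $K$ contains an element of $\cC$ with no fixed point in $J$.
\end{enumerate}
Then $N\subset K$.
\end{proposition}

\begin{proof}
Call the sets $g(J)$, $g\in K$, the translates of $J$.
By (1) and conjugation, $K$ contains every element of $G$ which fixes
some translate pointwise.
Let $\cC'$ be the set of all $r\in\cC\cap K$ such that some translate
contains no fixed point of $r$.
It is nonempty by (2).

Let $r\in\cC'$, let $J'$ be such a translate, and let $r'\in\cC$
cross $r$.
The sets $r^n(J')$ are translates of $J$.
They converge to the attracting point of $r$ as $n\to+\infty$, and to
the repelling point as $n\to-\infty$.
These two points lie in different sides of $r'$.
Hence each side of $r'$ contains a translate.
Each half of $r'$ is the identity on one side, and so it belongs to
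$K$.
Thus $r'\in K$, and $r'\in\cC'$.

Since $\cC$ is connected, $\cC'=\cC$.
Since $\cC$ generates $N$, we obtain $N\subset K$.
\end{proof}

The following consequence will be used in Section~\ref{sec:ideals}.

\begin{corollary}\label{cor:congruence}
\begin{enumerate}
\item Any two distinct points $x,y\in X$ lie in different sides of
some element of $\cC$.
\item Every $G$-invariant equivalence relation on $X$, other than
equality, identifies all points in each $N$-orbit.
\end{enumerate}
\end{corollary}

\begin{proof}
(1)\:
Fixed points of elements of $\cC$ are irrational, so they lie in the
two open arcs of $\PP\setminus\{x,y\}$.
Each of these arcs contains both fixed points of some element of
$\cC$: take $p_z^nr_0p_z^{-n}$, where $z\in X$ lies in the arc and $n$
is large.
An element with both fixed points in one arc cannot cross an element
with both fixed points in the other.
As $\cC$ is connected, some element of $\cC$ has a fixed point in each
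arc.
This element has the required property.

(2)\:
Let $Y$ be a class containing two distinct points $x,y$, and let $K$
be its setwise stabilizer in $G$.
Every element of $G$ fixing a point of $Y$ belongs to $K$.
Choose $r\in\cC$ as in (1).
One half of $r$ fixes $x$ and the other fixes $y$, so $r\in K$.
Proposition~\ref{prop:propagation} with $J=\{x\}$ gives $N\subset K$,
and hence $Nx\subset Y$.
The assertion follows because $\Lambda$ is transitive on $X$ and
normalizes $N$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Intersections with free subgroups}\label{sec:intersection}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We keep the notation of Section~\ref{sec:cocycle}.
The subgroups in Theorem~\ref{intro:intersection} are obtained by
conjugating $G$ by an element $b\in\cN$ of small support and adjoining
finitely many elements of $\Lambda$.
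Proposition~\ref{prop:propagation} bounds their intersections with
$\Lambda$ from below.
For the upper bound we count jumps at the points of $X$.
This is a standard device for piecewise linear and piecewise
projective groups; compare \cite{St}.

For $f\in\cN$ and $x\in X$, define $j_x(f)\in\Z$ by
$(f_x^-)^{-1}f_x^+=p_x^{\,j_x(f)}$.
This integer vanishes for all but finitely many $x$.
Put
\[
\delta(f):=\sum_{x\in X}j_x(f)\,\omega(x)\in\Z Q.
\]

\begin{lemma}\label{lem:jump}
For $f,g\in\cN$, one has
\begin{equation}\label{eq:jump}
\delta(fg)=\pi(g)^{-1}\delta(f)+\delta(g).
\end{equation}
For every left ideal $\fa\subset\Z Q$, the set $\delta^{-1}(\fa)$ is a
subgroup of $\cN$ containing $G$.
\end{lemma}

\begin{proof}
Let $x\in X$ and $y:=g(x)$.
Then $(fg)_x^\pm=f_y^\pm g_x^\pm$ and $(g_x^-)^{-1}p_yg_x^-=p_x$.
Therefore
\[
\left((fg)_x^-\right)^{-1}(fg)_x^+
=(g_x^-)^{-1}p_y^{\,j_y(f)}g_x^-\cdot(g_x^-)^{-1}g_x^+
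=p_x^{\,j_y(f)+j_x(g)}.
\]
Multiplying $j_x(fg)=j_y(f)+j_x(g)$ by $\omega(x)$, summing over $x$
and using \eqref{eq:equivariance}, we obtain \eqref{eq:jump}.
In particular $\delta(f^{-1})=-\pi(f)\delta(f)$, and so
$\delta^{-1}(\fa)$ is a subgroup.
The generators of $G$ have no breakpoints in $X$, so $\delta$ vanishes
on them.
\end{proof}

\begin{lemma}\label{lem:b}
There are a closed arc $J$ containing no fixed point of $r_0$ and an
element $b\in\cN$, equal to the identity outside $J$, such that
$\pi(b)=1$ and $\delta(b)=\pm1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:density}, choose a hyperbolic element $\gamma\in N$
with repelling point $t$ and attracting point $t'$, where $t$ is larger
than both fixed points of $r_0$ and $t+2<t'<\infty$.
Replacing $\gamma$ by a positive power, we may assume that
$\gamma(x)>x+2$ for some $x\in(t,t')$.
The continuous function $\gamma(x)-x-2$ on $[t,t']$ is negative at
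both ends, so it has two zeros.
Thus $p^{-1}\gamma$ is hyperbolic, and these zeros are irrational.
Let $s$ be one of them, and define
\[
b(x):=\begin{cases}
x&x\leq t,\\
\gamma(x)&t\leq x\leq s,\\
x+2&s\leq x,
\end{cases}
\qquad b(\infty):=\infty.
\]
The pieces $1,\gamma,p$ belong to $N$, so $b\in\cN$ and $\pi(b)=1$.
The only breakpoint in $X$ is $\infty$, where the two pieces are $p$
and $1$.
Since $\omega(\infty)=1$, we get $\delta(b)=\pm1$.
Take $J:=[t,\infty]$.
\end{proof}

\begin{theorem}\label{thm:intersection}
Let $\lambda_1,\dots,\lambda_l\in\Lambda$, and put
\[
Q':=\langle\pi(\lambda_1),\dots,\pi(\lambda_l)\rangle,\qquad
H:=\left\langle bGb^{-1},\,r_0,\,\lambda_1,\dots,\lambda_l\right\rangle.
\]
Then $H$ is finitely generated, acts minimally on $\PP$, and satisfies
\[
H\cap\Lambda=\pi^{-1}(Q').
\]
Moreover, a single homeomorphism $\PP\to\R/\Z$ conjugates $\Lambda$
and all these groups $H$ into $T$.
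\end{theorem}

\begin{proof}
The group $H$ is finitely generated because $G$ is.
It acts minimally because it contains $b\Lambda b^{-1}$.
The last assertion is Proposition~\ref{prop:embedding} for
$E=\langle G,b\rangle$.

Put $K:=G\cap H$.
If $g\in G$ fixes $J$ pointwise, then it commutes with $b$, and so
$g=bgb^{-1}\in K$.
We also have $r_0\in K$.
Proposition~\ref{prop:propagation} gives $N\subset H$, and hence
$\pi^{-1}(Q')\subset H\cap\Lambda$.

For the reverse inclusion, let $\fa$ be the kernel of the natural map
$\Z Q\to\Z[Q/Q']$.
It is a left ideal, and $1-q\in\fa$ holds exactly when $q\in Q'$.
For $\lambda\in\Lambda$ we have $\delta(\lambda)=0$, so
\eqref{eq:jump} and Lemma~\ref{lem:b} give
\[
\delta(b^{-1}\lambda b)
=\pi(\lambda)^{-1}\delta(b^{-1})+\delta(b)
=\pm\left(1-\pi(\lambda)^{-1}\right).
\]
Consequently,
\begin{equation}\label{eq:test}
b^{-1}\lambda b\in\delta^{-1}(\fa)\iff\pi(\lambda)\in Q'.
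\end{equation}
The group $b^{-1}Hb$ is generated by $G$, $b^{-1}r_0b$ and the elements
$b^{-1}\lambda_ib$.
By Lemma~\ref{lem:jump} and \eqref{eq:test}, it is contained in
$\delta^{-1}(\fa)$.
A second application of \eqref{eq:test} shows that
$\pi(\lambda)\in Q'$ for every $\lambda\in H\cap\Lambda$.
\end{proof}

This proves Theorem~\ref{intro:intersection}.
To deduce Corollary~\ref{intro:higman}, we use Higman's method of
recording a subgroup by a stable letter \cite{Hi}.

\begin{corollary}\label{cor:higman}
There is a free subgroup $\Phi\subset T$ of rank two such that the
following are equivalent for a subgroup $U\subset\Phi$.
\begin{enumerate}
\item $U$ is recursively enumerable.
\item $U=H\cap\Phi$ for a finitely generated subgroup $H\subset T$.
\item $U=H\cap\Phi$ for a finitely generated subgroup $H\subset T$
acting minimally on the circle.
\end{enumerate}
\end{corollary}

\begin{proof}
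Clearly (3) implies (2).
For any $\Phi$, condition (2) implies (1) because the word problem of
$T$ is solvable.

Let $\Phi_0$ be the free group on $q_1,q_2$.
Let $(S_n)_{n\geq0}$ be a standard enumeration of the recursively
enumerable sets of words in $q_1^{\pm1},q_2^{\pm1}$, and put
$U_n:=\langle S_n\rangle\subset\Phi_0$.
The group
\[
\left\langle q_1,q_2,t_0,t_1,\dots\mid
t_n^{-1}wt_n=w\quad(n\geq0,\ w\in S_n)\right\rangle
\]
is a multiple HNN extension of $\Phi_0$.
Britton's lemma gives
\[
\Phi_0\cap t_n^{-1}\Phi_0t_n=U_n.
\]
By Theorem~\ref{thm:classical} (1), this group embeds in a finitely
presented group $Q$.
Extend $q_1,q_2$ to a finite generating set of $Q$, apply the
construction of Section~\ref{sec:cocycle}, and put
$\Phi:=\langle s_1,s_2\rangle\subset\Lambda$.
Then $\pi$ maps $\Phi$ isomorphically onto $\Phi_0$.

Every recursively enumerable subgroup $U\subset\Phi$ is mapped onto
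some $U_n$.
Theorem~\ref{thm:intersection}, applied to $Q':=t_n^{-1}\Phi_0t_n$,
gives a group $H$ with $H\cap\Phi=\Phi\cap\pi^{-1}(Q')=U$.
Conjugating into $T$ by the homeomorphism of that theorem, which does
not depend on $U$, we obtain (3).
\end{proof}

\begin{corollary}\label{cor:membership}
There is a finitely generated subgroup $H\subset T$, acting minimally
on the circle, such that the halting problem reduces to membership in
$H$.
The distortion of $H$ in $T$ has no computable upper bound.
\end{corollary}

\begin{proof}
Let $s_1,s_2$ be a basis of $\Phi$, let $S\subset\Z_{\geq0}$ be the
halting set, and put
$U:=\langle s_1^{-n}s_2s_1^n\mid n\in S\rangle$.
This subgroup is recursively enumerable.
Choose $H$ as in Corollary~\ref{cor:higman} (3).
The elements $s_1^{-n}s_2s_1^n$, $n\geq0$, form a basis of a free
group, so
\[
s_1^{-n}s_2s_1^n\in H\iff n\in S.
\]
A computable bound on the distortion would reduce membership in $H$ to
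finitely many instances of the word problem in $T$, and would thus
decide $S$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Left ideals and further decision problems}\label{sec:ideals}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $Q$ again be an arbitrary finitely presented group, with the
notation of Section~\ref{sec:cocycle}.
By Proposition~\ref{prop:embedding} and Lemma~\ref{lem:lamps}, the
finitely generated group
\[
W:=\Z[X]\rtimes G
\]
embeds in $T$.
Extend $\omega$ to a linear surjection $\omega:\Z[X]\to\Z Q$.
By \eqref{eq:equivariance}, it is a map of $G$-modules when $G$ acts on
$\Z Q$ by left multiplication through $\pi$.
For a left ideal $\fa\subset\Z Q$ and for $\lambda\in\Lambda$, put
\[
W(\fa):=\omega^{-1}(\fa)\rtimes G,\qquad
a_\lambda:=e_{\lambda\infty}-e_\infty.
\]
Then $\omega(a_\lambda)=\pi(\lambda)-1$.

\begin{theorem}\label{thm:ideals}
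\begin{enumerate}
\item The map $\fa\mapsto W(\fa)$ is a bijection from the left ideals
of $\Z Q$ onto the subgroups between $W(0)$ and $W$.
\item If $\omega(v_1),\dots,\omega(v_l)$ generate the left ideal $\fa$,
then $W(\fa)$ is generated by $G$, $a_{r_0}$ and $v_1,\dots,v_l$.
\item One has $H_1(W(\fa))\cong H_1(G)\oplus(\Z\otimes_{\Z Q}\fa)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)\:
A subgroup of $W$ containing $G$ has the form $M\rtimes G$ for a
submodule $M\subset\Z[X]$.
The submodules containing $A:=\Ker\omega$ correspond to the left ideals
of $\Z Q$.

For the other assertions, note that $A$ is spanned by the vectors
$e_x-e_y$ with $x,y$ in the same $N$-orbit.
For any submodule $M\subset\Z[X]$, the condition $e_x-e_y\in M$ defines
a $G$-invariant equivalence relation on $X$.
Corollary~\ref{cor:congruence} (2) therefore shows that
\begin{equation}\label{eq:submodule}
e_x-e_y\in M\ \text{ for some }x\neq y\quad\Longrightarrow\quad
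A\subset M.
\end{equation}

(2)\:
We have $a_{r_0}\in A$ and $r_0\infty\neq\infty$.
By \eqref{eq:submodule}, the vector $a_{r_0}$ generates $A$ as a
module.
The assertion follows.

(3)\:
Let $M\subset A$ be the submodule spanned by the vectors $ga-a$, where
$g\in G$ and $a\in A$.
Put $y:=r_0\infty$.
By Corollary~\ref{cor:congruence} (1), a half $g$ of some element of
$\cC$ fixes $\infty$ and moves $y$.
Then $ga_{r_0}-a_{r_0}=e_{g(y)}-e_y$ belongs to $M$, and
\eqref{eq:submodule} gives $M=A$.
Thus the coinvariants of $A$ vanish.
By right exactness, the coinvariants of $\omega^{-1}(\fa)$ are those of
$\fa$, namely $\Z\otimes_{\Z Q}\fa$.
The abelianization of a semidirect product with abelian kernel is the
direct sum of the coinvariants of the kernel and the abelianization of
the quotient.
\end{proof}

\begin{corollary}\label{cor:further}
\begin{enumerate}
\item If $Q$ has unsolvable word problem, then the finitely generated
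subgroup $W(0)\subset T$ has unsolvable conjugacy problem.
\item The isomorphism problem for finitely generated subgroups of $T$
is unsolvable.
\item Some finitely generated subgroup of $T$ has unsolvable generation
problem.
\end{enumerate}
\end{corollary}

\begin{proof}
(1)\:
For $\lambda\in\Lambda$, put
\[
g_\lambda:=a_\lambda r_0a_\lambda^{-1}
=(a_\lambda-r_0\cdot a_\lambda)\,r_0\in W.
\]
Since $\pi(r_0)=1$, this element belongs to $W(0)$.
A word for it in the generators of $W(0)$ can be found by enumeration,
as $T$ has solvable word problem.
We claim that $g_\lambda$ is conjugate to $r_0$ in $W(0)$ if and only
if $\pi(\lambda)=1$.

If $\pi(\lambda)=1$, then $a_\lambda\in W(0)$ is a conjugator.
Conversely, suppose that $ag$ is a conjugator, where $a\in\Ker\omega$
and $g\in G$.
Then $(a-a_\lambda)g$ commutes with $r_0$, so the vector $a-a_\lambda$
is fixed by $r_0$.
The hyperbolic element $r_0$ has no finite orbit in $X$.
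Hence $a=a_\lambda$, and $\pi(\lambda)-1=\omega(a)=0$.
This proves the claim and (1).

(2)\:
Take $Q$ as in Theorem~\ref{thm:classical} (2).
For $\lambda\in\Lambda$, put $\fa_\lambda:=\Z Q\,(\pi(\lambda)-1)$.
By Theorem~\ref{thm:ideals} (2), a finite generating set of
$W(\fa_\lambda)$ can be computed from $\lambda$.
If $\pi(\lambda)=1$, then $W(\fa_\lambda)=W(0)$.
Otherwise $\pi(\lambda)$ has infinite order, so $\pi(\lambda)-1$ is not
a zero divisor and $\fa_\lambda$ is a free module of rank one.
In that case Theorem~\ref{thm:ideals} (3) gives
\[
H_1(W(\fa_\lambda))\cong H_1(W(0))\oplus\Z.
\]
These abelian groups are finitely generated, so they have different
ranks.
Thus $W(\fa_\lambda)\cong W(0)$ if and only if $\pi(\lambda)=1$.

(3)\:
Take $Q:=\FF_6\times\FF_6$, and let $\fa$ be its augmentation ideal.
Elements $u_1,\dots,u_l\in Q$ generate $Q$ if and only if
$u_1-1,\dots,u_l-1$ generate $\fa$ as a left ideal.
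By Theorem~\ref{thm:ideals}, the group $W(\fa)$ is finitely generated,
and
\[
\langle G,a_{r_0},a_{\lambda_1},\dots,a_{\lambda_l}\rangle=W(\fa)
\iff\langle\pi(\lambda_1),\dots,\pi(\lambda_l)\rangle=Q.
\]
The conclusion follows from Theorem~\ref{thm:classical} (3).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Comparison with earlier constructions}\label{sec:comparison}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We close by explaining why the proof for $V$ does not carry over to
$T$, and how the present argument is related to \cite{Ma}.

\subsection{Fibre products}

Mihailova's subgroup of $\Lambda\times\Lambda$ is generated by the
diagonal and the relators placed in one factor.
It meets that factor in $N$ because the two factors commute.
The following well-known consequence of \cite{GhS} and \cite{BS} rules
out this configuration in $T$.

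\begin{proposition}\label{prop:noproduct}
The group $T$ contains no subgroup isomorphic to $\Z\times\FF_2$.
\end{proposition}

\begin{proof}
Let $g\in T$ have infinite order.
Its rotation number is rational \cite{GhS}, so some power $g^n\neq1$
has a fixed point.
The boundary of the fixed set of $g^n$ is finite and nonempty, and it
is preserved by the centralizer of $g$.
A subgroup of finite index in this centralizer therefore acts
faithfully on a compact interval by piecewise linear homeomorphisms.
Such a group has no nonabelian free subgroup \cite{BS}.
\end{proof}

In Theorem~\ref{thm:intersection}, the commuting factor is replaced by
the elements of $G$ which fix $J$ pointwise.
They commute with $b$, so they lie in both $G$ and $bGb^{-1}$.
Proposition~\ref{prop:propagation} shows that, together with one
relator, they generate a group containing $N$.

\subsection{Subgroupoids and the group $F$}

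Kernels of cocycles with values in $\Z/m$ appear in
\cite[Examples 3.10 and 8.11]{Ma}, where an element on which the
cocycle is constant normalizes the kernel.
Our group $\cN$ is the analogous object for the cocycle of
Section~\ref{subsec:cocycle}.
Proposition~\ref{prop:propagation} takes the place of the generation
theorem \cite[Theorem 6.7]{Ma}.
Corollary~\ref{cor:congruence} corresponds to the verification of
primeness in \cite[Section 7]{Ma}, in which one nontrivial
identification forces all the others.
Here the forced identifications stop at the $N$-orbits, and the group
$Q$ survives in the quotient.

The free group $\Lambda$ is essential, since it moves finitely many
halves to all the axes in $\cC$.
There is no such group in $F$ \cite{BS}, and we do not settle the
membership problem for $F$.

\end{document}
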